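\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=false]{hyperref}

\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\Cl{\mathscr{C}}
\def\GG{\mathcal{G}}
\def\WW{\mathcal{W}}
\def\A{\mathcal{A}}
\def\bdr{\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential cluster repulsion on all transitive graphs]{Exponential cluster repulsion on all transitive graphs:\\ a Peierls argument for the whole supercritical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for bond percolation with any $p>p_c$ on any infinite transitive graph, the number of edges along which a finite cluster touches the infinite clusters has an exponential tail. This was conjectured by Pete, who proved it for $\Z^d$. We obtain the same tail for a larger quantity, the size of a minimum cut between the finite cluster and the infinite ones. The proof is a first moment bound for cutsets that avoid a truncated minimal spanning forest, and takes the recent supercritical sharpness theorem as input. The same bound shows that the percolation probability $\theta(p)$ is analytic on $(p_c,1]$ on every infinite transitive graph. We also deduce that cuts in an infinite cluster are comparable to cuts in the ambient graph, and we give a Cayley graph on which exponential repulsion fails for two infinite clusters.
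\end{abstract}

\maketitle

\section{Introduction and results}\label{s.intro}

In supercritical percolation, the cost of a large finite cluster should be proportional to the size of the interface that keeps it apart from the infinite cluster. The boundary of the finite cluster is the wrong notion of interface: already on $\Z^3$, slightly above $p_c$, it can be comparable to the volume, while the cost is only of surface order \cite{KZh}. Pete \cite{Pete} showed that on $\Z^d$ one does get exponential decay by counting only those boundary edges that lead to the infinite cluster, and he derived from this the isoperimetric profile of the infinite cluster. His proof rests on block renormalization. In this paper we prove the result on every transitive graph. See \cite{Grimm,LP} for background.

\medskip
Throughout, $G(V,E)$ is an infinite, connected, vertex-transitive graph of finite degree $\Delta$, with a fixed vertex $o$ and with $p_c=p_c(G)<1$. We write $B_r(x)$ for balls, $B_r:=B_r(o)$, and $\bdr S$ for the {\bf edge boundary} of $S\subset V$. In Bernoulli$(p)$ bond percolation, $\Cl_x$ is the cluster of $x$, and $\Cl_\infty$ is the union of all infinite clusters. For disjoint $A,B\subset V$, let $\tau(A,B)$ be the number of {\bf touching edges}, that is, of edges with one endpoint in $A$ and the other in $B$. For finite $A$, we also consider the {\bf minimum cut}
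\[
\cut(A,B):=\min\bigl\{|\bdr U| : A\subseteq U\subseteq V\setminus B,\ U\text{ finite}\bigr\}.
\]
Put $\Phi(A):=\cut(A,\emptyset)$, and let $\Phi(n):=\min\{|\bdr U|: n\le |U|<\infty\}$ be the {\bf isoperimetric profile} of $G$. Clearly $\cut(A,B)\ge\max\{\Phi(|A|),\tau(A,B)\}$. Our main result is the following.

\begin{theorem}\label{t.main}
For every $p_0>p_c$ there are $c>0$ and $C<\infty$ such that the following hold for all $p\in[p_0,1]$ and $t\ge1$.
\begin{itemize}
\item[\bf(i)] $\Pr_p\bigl(|\Cl_o|<\infty,\ \cut(\Cl_o,\Cl_\infty)\ge t\bigr)\le e^{-ct}$. In particular, for all $n\geq 1$,
\begin{equation}\label{e.repul}
\Pr_p\bigl(n\le|\Cl_o|<\infty,\ \tau(\Cl_o,\Cl_\infty)\ge t\bigr)\le\exp\bigl(-c\max\{\Phi(n),t\}\bigr).
\end{equation}
\item[\bf(ii)] For all $x,y\in V$, we have $\Pr_p\bigl(\Cl_x\ne\Cl_y,\ |\Cl_x|<\infty,\ \tau(\Cl_x,\Cl_y)\ge t\bigr)\le Ce^{-ct}$.
\end{itemize}
\end{theorem}

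For $G=\Z^d$, the bound (\ref{e.repul}) is \cite[Theorem 1.1]{Pete}. Whether it has an analogue on all transitive graphs is asked there, and the exponential decay in $t$ is Conjecture 12.32 of \cite{PGG}. For nonamenable graphs it follows from the exponential tail of finite cluster sizes, due to Hermon and Hutchcroft \cite{HH}. For graphs of polynomial growth it was proved by Martineau and Panagiotis \cite{MP}, using the local uniqueness theorem of Contreras, Martineau and Tassion \cite{CMT}. This left the amenable graphs of superpolynomial growth, such as Cayley graphs of lamplighter groups or of groups of intermediate growth; the conjecture is recorded as open in \cite{DLRSV}. On a general graph, Hutchcroft \cite{Hut} proved a sprinkled version, in which one counts only the edges from the finite $p$-cluster to the infinite $q$-clusters, for some $q<p$. The difficulty in passing to $q=p$ is that $\Cl_\infty$ may reach $\Cl_o$ through thin strands, which are destroyed by any decrease of $p$.

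The decay in $\Phi(n)$ alone is the supercritical sharpness theorem of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. We do not reprove it. It is our main input, in the following special case of \cite[Theorem 2]{DERST}: for each $p>p_c$ there is $c>0$ such that
\begin{equation}\label{e.DERST}
\Pr_p(S\nleftrightarrow\infty)\le e^{-c\,\Phi(S)}\qquad\text{for all finite }S\subset V.
\end{equation}
We also use that $p_c<1$ forces superlinear growth, and that for a transitive graph this implies
\begin{equation}\label{e.iso}
\Phi(n)\ge c_0\sqrt n\qquad\text{for all }n\ge1,
\end{equation}
with some $c_0>0$; see, e.g., \cite[Lemma 4.1]{HST}.

The rate in Theorem \ref{t.main} is optimal up to the constant; see the Remark at the end of Section \ref{s.repul}. On an amenable graph there is only one infinite cluster, so part (ii) covers every pair of clusters. In the nonuniqueness phase on a unimodular graph, Tim\'ar \cite{Timar} proved that two infinite clusters have only finitely many touching edges, and the possibility of an exponential bound in that setting is raised in \cite{Pete}. There is no such bound, so the finiteness assumption in (ii) cannot be dropped:

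\begin{proposition}\label{p.example}
The standard Cayley graph of $\Z^2*(\Z/2\Z)$ has $p_c<1/2$, and there are neighbors $x,y$ and constants $a,A>0$ such that, for all $t\ge1$,
\[
\Pr_{1/2}\bigl(\Cl_x\ne\Cl_y,\ |\Cl_x|=|\Cl_y|=\infty,\ \tau(\Cl_x,\Cl_y)\ge t\bigr)\ge a\,t^{-A}.
\]
\end{proposition}

As in \cite{Pete}, repulsion has consequences for isoperimetry. For a finite set $S$, let $\Cl_\infty^S$ be the set of vertices joined to infinity by an open path that avoids $S$, and let $\bdr^+_\Cl S$ be the set of open edges between $S$ and $\Cl_\infty^S$.

\begin{corollary}\label{c.iso}
For every $p\in(p_c,1)$ there are $\alpha,c>0$ and $C<\infty$ such that, for all $t\geq 1$, with probability at least $1-Ce^{-ct}$, every finite $S\ni o$ that is connected by open edges and has $\cut(S,\Cl_\infty^S)\ge t$ satisfies
\[
|\bdr^+_\Cl S|\ge\alpha\cut(S,\Cl_\infty^S).
\]
\end{corollary}

With the smaller quantity $\Phi(S)$ in place of $\cut(S,\Cl_\infty^S)$, this is the anchored isoperimetric inequality recently proved by Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven \cite{DLRSV}, by a method that bypasses cluster repulsion.

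Our proof of Theorem \ref{t.main} bounds the expected number of certain cutsets, each of which can be recognized by a local inspection. This gives more than a tail estimate. Let $\theta(p):=\Pr_p(|\Cl_o|=\infty)$.

\begin{theorem}\label{t.analytic}
On every infinite transitive graph with $p_c<1$, the function $\theta$ is analytic on $(p_c,1]$.
\end{theorem}

This was proved for $\Z^d$ by Georgakopoulos and Panagiotis \cite{GP}, answering a question of Kesten \cite{Kesten}, for nonamenable graphs in \cite{HH}, and for graphs of polynomial growth in \cite{MP}.

\medskip
Here is the idea of the proof. We order the edges, with the open ones first, and form a minimal spanning forest that is truncated so that all its components have at least $N$ vertices, but no two large clusters get joined. A large finite cluster is then surrounded by a closed cutset that avoids the forest. {\it In every configuration}, there are at most $e^{\eps t}$ cutsets of size $t$ that avoid the forest, where $\eps\to0$ as $N\to\infty$. Since this holds in every configuration, it holds on average under any measure, and we apply it to measures other than $\Pr_p$. First we plant rare local defects at a greatly increased rate. This shows that our cutsets cannot be concentrated on defects, such as the thin strands mentioned above. Then, away from the defects, we open short paths across the cutset. This shows that being closed costs $e^{-gt}$, with $g>0$ independent of $N$.

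The counting step is not new in its essentials. It uses Karger's contraction algorithm \cite{Karger}, modified so that a smallest piece is always contracted first. This modification comes from the AI-generated proof that isoperimetric dimension larger than 1 implies $p_c<1$, which is described and extended by Hartarsky, Severo and Teixeira \cite[Section 1.3]{HST}; it follows the idea of Easo, Severo and Tassion \cite{EST} of counting cutsets by sampling one at random. Those arguments work for $p$ close to 1, or for large edge weights. Our contribution is a way to use them for all $p>p_c$.

\medskip
\noindent{\bf Organization of paper.} Section \ref{s.count} contains the deterministic counting. Section \ref{s.repul} proves the Peierls estimate, Proposition \ref{p.peierls}, and deduces Theorem \ref{t.main}. Corollary \ref{c.iso}, Theorem \ref{t.analytic} and Proposition \ref{p.example} are proved in Sections \ref{s.iso}, \ref{s.analytic} and \ref{s.example}, respectively.

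\medskip
\noindent{\bf Some open problems.} We treat only bond percolation on infinite transitive graphs. Do the results hold for site percolation, and is there a version for the giant cluster of a finite transitive graph of bounded degree? Our constants are very poor as $p\downarrow p_c$; is the true decay rate in Theorem \ref{t.main} at least a power of $p-p_c$? Does the number of touching edges between two infinite clusters have an exponential tail for all but exceptional values of $p$?

\section{Counting cutsets that avoid large pieces}\label{s.count}

Call a finite set $U\subset V$ {\bf solid} if it is connected and all components of $V\setminus U$ are infinite. The {\bf closure} $\overline S$ of a finite connected set $S$ is its union with the finite components of $V\setminus S$. It is solid, and $\bdr\overline S\subseteq\bdr S$. By a {\bf cutset} we mean the boundary of a solid set containing $o$. A {\bf barrier} is a nonempty finite union of cutsets, and $\GG_t$ is the family of barriers with $t$ edges. Cutsets suffice for Theorem \ref{t.main}; general barriers are needed for Theorem \ref{t.analytic}.

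In this section, $N\ge1$, and $F\subseteq E$ is any set of edges such that every component of $(V,F)$ has at least $N$ vertices. All constants depend only on $G$. The first lemma is the contraction argument described in \cite{HST}, started from the components of $F$.

\begin{lemma}\label{l.karger}
For any $v\in V$ and $s\ge1$, the number of solid sets $U\ni v$ with $|\bdr U|=s$ and $\bdr U\cap F=\emptyset$ is at most $\exp(CN^{-1/3}s)$.
\end{lemma}

\begin{proof}
By (\ref{e.iso}), there are finitely many such sets. Assume there is at least one, and let $\Lambda$ be their union. Partition $V$ into pieces: the components of $(V,F)$ inside $\Lambda$, and the outer piece $V\setminus\Lambda$. A piece is {\it ordinary} if it contains neither $v$ nor $V\setminus\Lambda$. As long as there is an ordinary piece, select one of smallest cardinality, $P$, choose an edge of $\bdr P$ uniformly at random, and merge $P$ with the piece at the other end of this edge. When only two pieces remain, output the one containing $v$.

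Fix one of our sets $U$. It is the output if no edge of $\bdr U$ is ever chosen. As long as none has been chosen, each piece lies inside or outside $U$. The selected piece $P$ then has a boundary edge that is not in $\bdr U$: if $P\subset U$, this is because $U$ is connected and $v\in U\setminus P$; otherwise, because $P$ is finite and $V\setminus U$ has no finite components. Write $d=|\bdr P|$ and $k=|\bdr P\cap\bdr U|\le d-1$. By concavity of the logarithm and (\ref{e.iso}), the probability of avoiding $\bdr U$ in this step is
\[
1-\frac kd\ \ge\ \exp\Bigl(-\frac{2k\log d}{d}\Bigr)\ \ge\ \exp\bigl(-C'k\,|P|^{-1/3}\bigr).
\]
Charge $C'|P|^{-1/3}$ to each of the $k$ ends of edges of $\bdr U$ that lie in $P$. After the step, $P$ belongs to a piece that is either not ordinary or at least twice as large. Hence each of the $2s$ ends is charged at most $C'\sum_{j\ge0}(2^jN)^{-1/3}$ in total, in every run that avoids $\bdr U$. So $U$ is the output with probability at least $\exp(-CN^{-1/3}s)$. These probabilities sum to at most 1.
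\end{proof}

The {\bf parts} of a barrier $\Gamma$ are the finite components of $(V,E\setminus\Gamma)$. If $U\ni o$ is solid and $\bdr U\subseteq\Gamma$, then $U$ is a union of parts. Therefore
\begin{equation}\label{e.parts}
\Gamma=\bigcup_P\bdr P\qquad\text{and}\qquad\sum_P|\bdr P|\le2|\Gamma|,
\end{equation}
where $P$ runs over the parts.

\begin{lemma}\label{l.count}
There is $c_1<\infty$ such that at most $\exp(c_1N^{-1/3}t)$ barriers in $\GG_t$ are disjoint from $F$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a barrier disjoint from $F$, and let $P$ be one of its parts. Every edge of $\bdr P$ lies in a cutset $\bdr U\subseteq\Gamma$, so $P$ is inside such a $U$ or adjacent to a part inside it. As $U$ is connected and contains $o$, the adjacency graph of the parts is connected.

Next, let $H$ be a finite component of $V\setminus P$, and take a cutset $\bdr U\subseteq\Gamma$ containing an edge between $H$ and $P$. If $P\subseteq U$, then $V\setminus U$ has a component inside $H$, which is impossible. So $U$ avoids $P$ and meets $H$, hence $o\in U\subseteq H$. Thus $P=\overline P\setminus H$, where $H$ is either empty or a solid set containing $o$, and $\bdr P$ is the disjoint union of $\bdr\overline P$ and $\bdr H$.

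Call a set a {\it candidate} if it is a part of some barrier disjoint from $F$. By Lemma \ref{l.karger}, at most $s\exp(CN^{-1/3}s)$ candidates with boundary size $s$ contain a given vertex. By (\ref{e.iso}), there are none unless $s\ge c_0\sqrt N$. Put $a=AN^{-1/3}$, with $A\ge C$ so large that, for all $N\geq 1$,
\[
\sum_{s\ge c_0\sqrt N}se^{-as}\le 4a^{-2}e^{-ac_0\sqrt N/2}\le a.
\]
Consider finite rooted trees of candidates, in which the children of $P$ are indexed by distinct edges of $\bdr P$, and each child contains the outer endpoint of its edge. Give such a tree the weight $\prod_Pe^{-3a|\bdr P|}$. Let $w_k$ be the supremum, over $v\in V$, of the total weight of the trees of height at most $k$ whose root contains $v$, and let $w_{-1}=0$. If $w_{k-1}\le a$, then
\[
w_k\le\sum_{s\ge c_0\sqrt N}se^{as}e^{-3as}(1+a)^s\le a.
\]
So $w_k\le a$ for all $k$. By (\ref{e.parts}), each $\Gamma\in\GG_t$ disjoint from $F$ is determined by a spanning tree of its parts, rooted at the part of $o$, and this tree has weight at least $e^{-6at}$. Hence there are at most $ae^{6at}\le e^{7at}$ such barriers.
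\end{proof}

\section{Proof of the exponential cluster repulsion}\label{s.repul}

Fix $p_0\in(p_c,1)$, and put $q_0:=(p_c+p_0)/2$. Constants may now depend on $G$ and $p_0$. We will need supercritical sharpness with a constant that is uniform in the parameter. We get it from (\ref{e.DERST}) by the sprinkling argument of \cite{Hut,DERST}.

\begin{lemma}\label{l.uniform}
There is $c_2>0$ such that, for all $q\ge q_0$, all finite $S\subset V$ and all $s\ge1$,
\[
\Pr_q(S\nleftrightarrow\infty)\le e^{-c_2\Phi(S)}\qquad\text{and}\qquad\Pr_q(s\le|\Cl_o|<\infty)\le e^{-c_2\Phi(s)}.
\]
\end{lemma}

\begin{proof}
The first bound follows from (\ref{e.DERST}) by monotonicity. For the second, fix $q_1\in(p_c,q_0)$, and let $\Psi(S):=\tau(S,\Cl_\infty^S)$. Since $\Pr_{q_1}(S\nleftrightarrow\infty)=\E_{q_1}(1-q_1)^{\Psi(S)}$, the bound (\ref{e.DERST}) and Markov's inequality give an $a>0$ such that
\begin{equation}\label{e.Psi}
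\Pr_{q_1}\bigl(\Psi(S)\ge a\Phi(S)\bigr)\ge1/2\qquad\text{whenever $\Phi(S)$ is large enough.}
\end{equation}
Use the monotone coupling. Let $\Cl_o$ be the $q$-cluster of $o$, and $\Cl'$ the union of the infinite $q_1$-clusters. Conditioning on $\Cl_o=S$ reveals only edges incident to $S$. So, for large $s$,
\[
\tfrac12\,\Pr_q(s\le|\Cl_o|<\infty)\le\Pr\bigl(|\Cl_o|<\infty,\ \tau(\Cl_o,\Cl')\ge a\Phi(s)\bigr).
\]
Now reveal instead the whole $q_1$-configuration, and the $q$-states of the edges not incident to $\Cl'$. If $\Cl_o$ is to be finite, it must be the $q$-cluster of $o$ in $V\setminus\Cl'$, which is now known, and all edges from it to $\Cl'$ must be $q$-closed. These edges are $q$-closed independently, with probability $(1-q)/(1-q_1)$ each. So the right side is at most $\bigl((1-q_0)/(1-q_1)\bigr)^{a\Phi(s)}$. Bounded values of $s$ are covered by $\Pr_q(|\Cl_o|<\infty)\le1-\theta(q_0)<1$.
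\end{proof}

If $G$ is nonamenable, then $\Phi(s)\ge cs$. Since $\cut(\Cl_x,B)\le\Delta|\Cl_x|$, Theorem \ref{t.main} follows from Lemma \ref{l.uniform} in this case. Amenable transitive graphs are unimodular \cite{SW}, so {\it for the rest of this section we assume that $G$ is unimodular}. This means that the Mass Transport Principle holds: $\sum_x f(o,x)=\sum_x f(x,o)$ for every $f:V^2\to[0,\infty]$ that is invariant under the diagonal action of the automorphisms \cite[Chapter 8]{LP}.

\medskip
\noindent{\bf The truncated forest.} We will choose a large integer $m$ and then a small $\eta\in(0,(p_0-q_0)/2]$. Put $r:=\lceil(\log m)^3\rceil$. For $p\in[p_0,1)$, give the edges independent {\bf states} $\xi(e)\in\{0,1,2,3\}$, with probabilities
\[
p-2\eta,\qquad\eta,\qquad\eta,\qquad1-p.
\]
Edges of state 3 are closed and the others are open, so the open edges have law $\Pr_p$. The components formed by the edges of state 0 are called {\bf cores}. They are the clusters of a percolation with parameter $p-2\eta\ge q_0$. A core is {\bf heavy} if it has at least $m$ vertices, and {\bf light} otherwise. Let $h(v)$ be the minimum of $r+1$ and the distance in $G$ from $v$ to the union of the heavy cores. The {\bf rank} of an edge $e=uv$ is $\xi(e)$ if $e$ is open, and $3+\min\{h(u),h(v)\}$ if $e$ is closed. Write $e\prec f$ if $e$ has smaller rank than $f$, breaking ties by a total order on $E$. For now, this tie-breaking order is fixed and arbitrary.

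For $N\ge1$, let $F_N$ be the set of edges $e$ that have an endpoint whose component in the graph $(V,\{f:f\prec e\})$ has fewer than $N$ vertices. Apart from some edges that close up short cycles, this is a truncation of the wired minimal spanning forest \cite[Chapter 11]{LP}. Note that $F_N$ increases with $N$, and that
\begin{equation}\label{e.first}
\text{if }1\le|S|<N,\text{ then the $\prec$-first edge of $\bdr S$ belongs to }F_N.
\end{equation}
In particular, every component of $(V,F_N)$ has at least $N$ vertices. Call a set of edges {\bf $N$-free} if it is disjoint from $F_N$. By Lemma \ref{l.count},
\begin{equation}\label{e.count}
\#\{\Gamma\in\GG_t:\Gamma\text{ is $N$-free}\}\le\exp(c_1N^{-1/3}t)\qquad\text{for {\it every} }\xi\in\{0,1,2,3\}^E.
\end{equation}
We call $\Gamma$ closed if all its edges are closed. Our main estimate is the following.

\begin{proposition}\label{p.peierls}
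One can choose $m$, $\eta$, $N_0$ and $c_3,C_3>0$ such that, for all $p\in[p_0,1)$, all tie-breaking orders and all $t\ge1$,
\[
\sum_{\Gamma\in\GG_t}\Pr(\Gamma\text{ is closed and $N_0$-free})\le C_3e^{-c_3t}.
\]
\end{proposition}

For the proof, define the {\bf descent} from a vertex $x$ as follows. Let $S_0$ be the core of $x$. If $S_i$ contains a heavy core, or $i=r$, stop. Otherwise, let $e_i$ be the $\prec$-first edge of $\bdr S_i$, and get $S_{i+1}$ by adding to $S_i$ the core at the other end of $e_i$. We say that the descent {\it uses} the edges $e_i$. Whenever $e_i$ is defined, $|S_i|<rm$. So the edges used lie inside $B_{rm}(x)$, and by (\ref{e.first}) they belong to $F_N$ for all $N\ge rm$.

Call $x$ {\bf remote} if $h(x)=r+1$, and {\bf disturbed} if it is not remote and its descent uses an open edge. If $x$ is neither, then its descent ends in a heavy core, which we denote by $D(x)$. Indeed, suppose that $j:=\min_{S_i}h\in[1,r]$. Some edge of $\bdr S_i$ leads to a vertex with $h=j-1$, and has rank at most $3+(j-1)$. As $e_i$ is closed and has no larger rank, its outer endpoint has $h\le j-1$. So the minimum of $h$ drops in every step, and reaches 0 within $r$ steps.

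A {\bf pattern} $W$ is an assignment of states to a finite set of edges, $\supp W$. It {\it occurs} if $\xi$ agrees with it, and $\Pr(W)$ is the probability of this. It is {\bf attached} to $\Gamma$ if its support contains an edge of $\Gamma$, or an edge used by the descent from an endpoint of an edge of $\Gamma$. The next lemma says that free barriers cannot collect many rare patterns. Put
\[
\ell:=3\Delta m|B_r|.
\]
The rank of an edge can be found by revealing, adaptively, the states of at most $\ell$ edges, including the edge itself.

\begin{lemma}\label{l.rare}
Let $M\ge\max\{c_1,6\Delta\ell\}$ be an integer, and let $\WW$ be a family of patterns such that
\[
\sum_{W\in\WW:\ e\in\supp W}\Pr(W)\le M^{-20}\qquad\text{for every }e\in E.
\]
Let $\A(\Gamma)$ be the event that $\Gamma$ is $M^9$-free, and that at least $|\Gamma|/M^2$ patterns of $\WW$ with pairwise disjoint supports occur and are attached to $\Gamma$. Then $\sum_{\Gamma\in\GG_t}\Pr(\A(\Gamma))\le\exp(-t/M^2)$.
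\end{lemma}

\begin{proof}
Put $N=M^9$, $\rho=M^{-20}$, $b=\lceil t/M^2\rceil$ and $L=tM^{10}$; note that $N\ge rm$. Whether $e\in F_N$ can be decided from the ranks of at most $2\Delta N$ edges. The edges used by a descent can be found by revealing at most $2\Delta rm\ell$ states. So, for each $\Gamma\in\GG_t$, we can fix a deterministic adaptive procedure that reveals at most $6\Delta N\ell t\le L$ states, decides whether $\Gamma$ is $N$-free, and runs the descents from all endpoints of edges of $\Gamma$. The states it reveals form a pattern, the {\it transcript}. Every pattern attached to $\Gamma$ meets the support of the transcript.

Let $\mathcal K$ be the set of pairs $(\Gamma,K)$, where $\Gamma\in\GG_t$ and $K$ is a possible transcript for $\Gamma$ whose verdict is that $\Gamma$ is $N$-free. Distinct transcripts for the same $\Gamma$ cannot occur together. So, by (\ref{e.count}), in every configuration there are at most $\exp(c_1t/M^3)$ pairs in $\mathcal K$ for which $K$ occurs. The sum we want to bound is at most
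\[
\Sigma:=\sum_{(\Gamma,K)\in\mathcal K}\ \sum_{\{W_1,\dots,W_b\}}\Pr(K')\prod_{i=1}^b\Pr(W_i).
\]
Here the inner sum runs over sets of $b$ patterns of $\WW$ that are consistent with $K$, and whose supports are pairwise disjoint and all meet $\supp K$; and $K'$ is the restriction of $K$ to the edges outside these supports.

Let $\lambda:=b/(\rho L)$. Independently of $\xi$ and of each other, plant each $W\in\WW$ a Poisson number of times, with mean $\lambda\Pr(W)$. Define a configuration $\xi^*$: an edge covered by exactly one planted pattern takes the state prescribed by that pattern, and all other edges keep their state in $\xi$. Fix $(\Gamma,K)$. The total intensity of the patterns meeting $\supp K$ is at most $\lambda\rho L=b$. So, with probability at least $e^{-b}\lambda^b\prod_i\Pr(W_i)$, the planted patterns meeting $\supp K$ are exactly $W_1,\dots,W_b$, once each. If, in addition, $K'$ occurs in $\xi$, then $K$ occurs in $\xi^*$. These events are disjoint for different sets $\{W_1,\dots,W_b\}$. Therefore
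\[
e^{-b}\lambda^b\,\Sigma\le\sum_{(\Gamma,K)\in\mathcal K}\Pr(K\text{ occurs in }\xi^*)\le\exp(c_1t/M^3)\le\exp(t/M^2).
\]
Finally, $e/\lambda\le eM^{-8}\le e^{-2}$, so $\Sigma\le\exp(t/M^2-2b)\le\exp(-t/M^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.peierls}]
Let $n\ge rm$ be an integer, to be chosen after $m$ and $\eta$. A vertex $x$ that is neither remote nor disturbed is {\bf good} if $|D(x)|\ge n$. Otherwise it is {\bf $s$-bad}, for the value $s\in\{m,2m,4m,\dots\}$ with $s\le|D(x)|<2s$; note that $s<n$. By the endpoints of $\Gamma\in\GG_t$ we mean the endpoints of its edges. In Steps 1--3 we use Lemma \ref{l.rare} to show that most endpoints are good.

\medskip
\noindent{\it Step 1: at least $t/(8\Delta)$ remote endpoints.} Put $\zeta=m|B_r|$ and $M=6\Delta\ell=18\Delta^2\zeta$. For a remote $x$, let $Z(x)$ be the union of the cores that meet $B_r(x)$. They are all light, so $|Z(x)|\le\zeta$. Let $W(x)$ be the restriction of $\xi$ to the edges incident to $Z(x)$, and let $\WW$ consist of all patterns that can arise in this way. If a possible value of $W(x)$ occurs, then $x$ is remote and $W(x)$ takes that value. So, for an edge $e$, the Mass Transport Principle, Lemma \ref{l.uniform} and (\ref{e.iso}) give
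\begin{align*}
\sum_{W\in\WW:\ e\in\supp W}\Pr(W)&\le2\sum_x\Pr\bigl(x\text{ remote},\ o\in Z(x)\bigr)\\
&=2\,\E\bigl[|Z(o)|;\ o\text{ remote}\bigr]\le2\zeta\exp\bigl(-c_0c_2|B_r|^{1/2}\bigr).
\end{align*}
Since $|B_r|\ge(\log m)^3$, this is at most $M^{-20}$ if $m$ is large.

A vertex lies in $Z(x)$ for at most $\zeta$ remote vertices $x$, since its core must be light and within distance $r$ of $x$. So $\supp W(x)$ meets $\supp W(x')$ for at most $(\Delta+1)\zeta^2$ remote vertices $x'$. If $\Gamma$ has $t/(8\Delta)$ remote endpoints, we can therefore choose greedily at least $t/(8\Delta(\Delta+1)\zeta^2)\ge t/M^2$ of their patterns with disjoint supports. Each of these supports contains an edge of $\Gamma$.

\medskip
\noindent{\it Step 2: at least $tm/(8\Delta s)$ endpoints that are $s$-bad.} Put $M=s^2(\Delta m)^r$. For large $m$, this is at least $6\Delta\ell$, because $|B_r|\le2\Delta^r$. Let $\WW$ consist of the possible restrictions of $\xi$ to the edges incident to a core $D$ with $s\le|D|<2s$. By Lemma \ref{l.uniform} and (\ref{e.iso}), the sum in Lemma \ref{l.rare} is at most $2\exp(-c_0c_2\sqrt s)$. Since $\log M=O((\log s)^4)$, this is at most $M^{-20}$ for all $s\ge m$, if $m$ is large.

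If $D(x)=D$, then $x\in D$, or $x$ is joined to $D$ by a chain of at most $r$ light cores, each adjacent to the next. So there are at most $|D|\sum_{i=0}^r(\Delta m)^i\le4s(\Delta m)^r$ such vertices $x$. Also, $D$ is adjacent to fewer than $2\Delta s$ other cores. Hence, if $\Gamma$ has $tm/(8\Delta s)$ endpoints that are $s$-bad, then among their cores $D(x)$ we can find at least
\[
\frac{tm}{64\Delta^2s^3(\Delta m)^r}\ge\frac t{M^2}
\]
that are pairwise nonadjacent. The corresponding patterns have disjoint supports. They are attached to $\Gamma$, since $D(x)$ contains either $x$ or an endpoint of the last edge used by the descent from $x$.

We now fix $m$, large enough for Steps 1 and 2 and with $6\Delta\ell\ge c_1$. This choice does not depend on $\eta$ or $n$.

\medskip
\noindent{\it Step 3: at least $t/(8\Delta)$ disturbed endpoints.} Put $M=18\Delta^2m|B_{rm}|\ge6\Delta\ell$, and fix $\eta$ so small that $2\eta\le M^{-20}$. Let $\WW$ consist of the patterns that give state 1 or 2 to a single edge. An edge is used by the descents from at most $|B_{rm}|$ vertices. So $t/(8\Delta)$ disturbed endpoints give at least $t/(8\Delta|B_{rm}|)\ge t/M^2$ such patterns, on distinct edges and attached to $\Gamma$.

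\medskip
\noindent{\it Step 4: few endpoints that are not good.} If $\Gamma$ is in none of the above situations, then at most $t/(2\Delta)$ of its endpoints are not good. So at least $t/2$ of its edges have two good endpoints; call these the good edges. Let $\A^*(\Gamma)$ be the event that $\Gamma$ is closed, is $n$-free, and has at least $t/2$ good edges. We claim that
\begin{equation}\label{e.gain}
\Pr(\A^*(\Gamma))\le e^{-gt}\,\Pr(\Gamma\text{ is $n$-free}),
\end{equation}
where $g:=\frac12\log\bigl(1+(\eta/2)^J\bigr)$ and $J:=2\Delta|B_{rm}|$. Note that $g$ does not depend on $n$.

These events, and the set of good edges, depend on finitely many states. So we may work in a finite product space. Let $\xi\in\A^*(\Gamma)$. For a good endpoint $x$, the descent gives a path $\gamma_x$ from $x$ to $D(x)$ inside $B_{rm}(x)$, made of edges of state 0 and of closed edges that belong to $F_n$. Since $\Gamma$ is closed and $n$-free, $\gamma_x$ avoids $\Gamma$. Given any set $T$ of good edges, define $\xi^T$ as follows: for each $xy\in T$, give state 1 to the closed edges of $\gamma_x$ and $\gamma_y$, and give state 2 to $xy$.

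We check that $\Gamma$ is $n$-free in $\xi^T$. The cores have not changed, so neither has $h$. Thus the modified edges have moved to lower ranks, and all other edges have kept their ranks. For $e\in\Gamma\setminus T$, the set of edges preceding $e$ has only grown, so still $e\notin F_n$. An edge $e\in T$ has rank 2, and each of its endpoints is joined by edges of rank at most 1 to a core with at least $n$ vertices. So again $e\notin F_n$.

For each $xy\in T$, the modifications take place among the at most $J$ edges incident to $B_{rm}(x)\cup B_{rm}(y)$, and each of them multiplies the probability by $\eta/(1-p)\ge\eta$. Hence $\Pr(\xi^T)\ge\eta^{J|T|}\Pr(\xi)$. The configuration $\xi^T$ determines $T$, as the set of open edges of $\Gamma$, and it comes from at most $2^{J|T|}$ pairs $(\xi,T)$. Therefore
\[
\Pr(\Gamma\text{ is $n$-free})\ge\sum_{\xi\in\A^*(\Gamma)}\sum_T2^{-J|T|}\Pr(\xi^T)\ge\bigl(1+(\eta/2)^J\bigr)^{t/2}\,\Pr(\A^*(\Gamma)),
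\]
which is (\ref{e.gain}).

Now fix $n\ge rm$ with $c_1n^{-1/3}\le g/2$. By (\ref{e.gain}) and (\ref{e.count}),
\[
\sum_{\Gamma\in\GG_t}\Pr(\A^*(\Gamma))\le e^{-gt/2}.
\]
Only finitely many values $s<n$ appear in Step 2, so Steps 1--3 involve finitely many values of $M$. Let $N_0$ be at least $n$, and at least $M^9$ for each of them. If $\Gamma$ is closed and $N_0$-free, then either $\A^*(\Gamma)$ holds, or one of the finitely many events $\A(\Gamma)$ given by Steps 1--3 does. Lemma \ref{l.rare} completes the proof.
\end{proof}

From now on, the tie-breaking order is given by i.i.d.\ uniform labels on the edges, independent of $\xi$. This makes the construction invariant, and Proposition \ref{p.peierls} remains true by averaging. Let $R_N(x)$ be the component of $x$ in the graph formed by the open edges together with $F_N$.

\begin{lemma}\label{l.enclose}
The set $R_N(x)$ contains at most one cluster with at least $N$ vertices. Almost surely, if $N\le|\Cl_x|<\infty$, then $R_N(x)$ is finite.
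\end{lemma}

\begin{proof}
Suppose that a self-avoiding path of edges that are open or in $F_N$ joins two distinct clusters, each with at least $N$ vertices. The path contains a closed edge, so its $\prec$-last edge $e$ is closed, and $e\in F_N$. But all open edges, and all other edges of the path, precede $e$. So each endpoint of $e$ is joined to at least $N$ vertices by edges preceding $e$, a contradiction.

For the second claim, let each vertex $v$ for which $R_N(v)$ contains a finite cluster with at least $N$ vertices send a unit mass, spread evenly over this unique cluster. By the Mass Transport Principle, the expected mass received by $x$ is at most 1. If $N\le|\Cl_x|<\infty$, the mass received is $|R_N(x)|/|\Cl_x|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The case $p=1$ is trivial, so let $p\in[p_0,1)$. Write $R(x)=R_{N_0}(x)$, and suppose first that $t>\Delta N_0$.

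(i) If $\Cl_o$ is finite and $\cut(\Cl_o,\Cl_\infty)\ge t$, then $|\Cl_o|\ge N_0$. By Lemma \ref{l.enclose}, $R(o)$ is a.s.\ finite. Its closure $U$ is then solid, contains $\Cl_o$ and avoids $\Cl_\infty$, so $|\bdr U|\ge t$. The cutset $\bdr U\subseteq\bdr R(o)$ is closed and $N_0$-free. By Proposition \ref{p.peierls}, such a cutset exists with probability at most $\sum_{u\ge t}C_3e^{-c_3u}$. This proves (i) for large $t$. For bounded $t$, use $\Pr_p(|\Cl_o|<\infty)\le1-\theta(p_0)$ and decrease $c$.

(ii) If $\Cl_y$ is infinite, apply (i). Otherwise both clusters are finite, and each has at least $N_0$ vertices. By Lemma \ref{l.enclose}, $R(x)$ and $R(y)$ are disjoint finite connected sets. Take a self-avoiding ray from $x$, and consider its last vertex in $R(x)\cup R(y)$. By symmetry, suppose that it lies in $R(y)$. Then $R(y)$ avoids the closure $U$ of $R(x)$. So $\bdr U$ is closed, is $N_0$-free, and contains all edges between $\Cl_x$ and $\Cl_y$. Apply Proposition \ref{p.peierls} with $x$, or with $y$, in place of $o$.
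\end{proof}

\noindent{\it Remark.} For fixed $p\in(p_c,1)$, the decay in $t$ cannot be faster than exponential. It is known that $\Pr_p(n\le|\Cl_o|<\infty)\ge e^{-C\Phi(n)}$; see \cite{EST} and \cite[Section 1.1]{DERST}. Condition on $\Cl_o$ and apply (\ref{e.Psi}) with $q_1=p$. For large $n$ we get
\[
\Pr_p\bigl(|\Cl_o|<\infty,\ \tau(\Cl_o,\Cl_\infty)\ge a\Phi(n)\bigr)\ge\tfrac12e^{-C\Phi(n)}.
\]
Since $\Phi(n)\to\infty$ and $\Phi(n+1)\le\Phi(n)+\Delta$, this gives a lower bound $e^{-C't}$ for all large $t$.

\section{Proof of the isoperimetric inequality}\label{s.iso}

\begin{proof}[Proof of Corollary \ref{c.iso}]
We use the surgery of \cite[Appendix]{ChPP} and \cite[Section 3]{Pete}. Suppose that $S$ violates the claim in a configuration $\omega$, and close the edges of $\Pi:=\bdr^+_\Cl S$. In the new configuration $\omega'$, the cluster of $o$ is finite and contains $S$, and $\Cl_\infty(\omega')=\Cl_\infty^S(\omega)$. Hence $u:=\cut(\Cl_o(\omega'),\Cl_\infty(\omega'))$ satisfies $u\ge t$ and $|\Pi|\le\alpha u$. Moreover, $\Pi$ is a subset of the at most $u$ touching edges between $\Cl_o(\omega')$ and $\Cl_\infty(\omega')$. Writing $Q=\max\{1,p/(1-p)\}$, Theorem \ref{t.main} bounds the probability of a violation by
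\[
\sum_{u\ge t}e^{-cu}\sum_{k\le\alpha u}\binom uk Q^k.
\]
If $\alpha$ is small enough, the inner sum is at most $e^{cu/2}$.
\end{proof}

\section{Analyticity of the percolation probability}\label{s.analytic}

As in \cite{GP,MP}, we expand $1-\theta$ by inclusion--exclusion into a series of polynomials. The interfaces used there are disjoint, whereas our cutsets may overlap, so we need to control the coefficients.

For $Y\subseteq E$, let $f(Y)=1$ if $Y$ contains a cutset, and $f(Y)=0$ otherwise. Equivalently, $f(Y)=1$ iff the component of $o$ in $(V,E\setminus Y)$ is finite. For a finite $\Gamma\subset E$, put
\[
\mu(\Gamma):=\sum_{Y\subseteq\Gamma}(-1)^{|\Gamma\setminus Y|}f(Y).
\]
If some edge of $\Gamma$ lies in no cutset contained in $\Gamma$, then the terms cancel in pairs. Also, $\mu(\emptyset)=0$. So $\mu$ vanishes except on barriers. If a set $X\subseteq E$ contains only finitely many cutsets, then M\"obius inversion on their union gives
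\begin{equation}\label{e.mobius}
f(X)=\sum_{t\ge1}\ \sum_{\Gamma\in\GG_t}\mu(\Gamma)\,\mathbf 1_{\{\Gamma\subseteq X\}}.
\end{equation}

\begin{lemma}\label{l.mu}
If $\Gamma\in\GG_t$ has $j$ parts, then $|\mu(\Gamma)|\le\sum_{i<j}\binom ti$.
\end{lemma}

\begin{proof}
For $Y\subseteq\Gamma$, compute $f(Y)$ by the following decision tree. Start with $R$ equal to the part of $o$. While $\bdr R$ has an edge that has not been asked about, ask whether the first such edge is in $Y$. If it is not, add to $R$ the component of $(V,E\setminus\Gamma)$ at its other end, and stop with $f=0$ if this component is infinite. When all edges of $\bdr R$ have been asked about, stop with $f=1$.

The sets $Y$ that lead to a given leaf contribute 0 to $\mu(\Gamma)$, unless $f=1$ at this leaf and all $t$ edges were asked about. In that case they contribute $\pm1$. Such leaves correspond to distinct sequences of $t$ answers, of which fewer than $j$ are negative.
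\end{proof}

\begin{proof}[Proof of Theorem \ref{t.analytic}]
We begin with $p=1$. Lemma \ref{l.count}, with $N=1$ and $F=\emptyset$, gives $|\GG_t|\le e^{c_1t}$, and $|\mu(\Gamma)|\le2^{|\Gamma|}$. So, for a percolation parameter $z$ close to 1, the set $X$ of closed edges a.s.\ contains finitely many cutsets, and (\ref{e.mobius}) gives $1-\theta(z)=\sum_\Gamma\mu(\Gamma)(1-z)^{|\Gamma|}$. This series converges in a complex neighborhood of 1.

Now let $p\in(p_c,1)$. The nonamenable case is proved in \cite{HH}, so we may assume that $G$ is unimodular. Take $p_0\in(p_c,p)$ and the constants of Proposition \ref{p.peierls}. If $\Gamma\in\GG_t$ is $N$-free in some configuration, then each of its parts has at least $N$ vertices, so by (\ref{e.parts}) it has at most $2t/\Phi(N)$ parts. By Lemma \ref{l.mu}, we can fix $N\ge N_0$ so large that $|\mu(\Gamma)|\le e^{c_3t/4}$ for all such $\Gamma$.

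Run the construction of Section \ref{s.repul} with a parameter $z\in[p_0,1)$, keeping $m$ and $\eta$ fixed. Let $X$ be the set of closed edges that are not in $F_N$. By Proposition \ref{p.peierls}, it a.s.\ contains finitely many cutsets. By Lemma \ref{l.enclose}, on the event $|\Cl_o|\ge N$, the cluster $\Cl_o$ is finite iff $f(X)=1$, almost surely. Hence (\ref{e.mobius}) gives
\begin{equation}\label{e.series}
1-\theta(z)=\Pr_z(|\Cl_o|<N)+\sum_{t\ge1}\ \sum_{\Gamma\in\GG_t}\mu(\Gamma)\,\pi_\Gamma(z),
\end{equation}
where $\pi_\Gamma(z)$ is the probability that $|\Cl_o|\ge N$ and $\Gamma$ is closed and $N$-free. Taking expectations term by term is justified by Proposition \ref{p.peierls} and the bound on $\mu$.

The first term of (\ref{e.series}) is a polynomial. Given the tie-breaking order, the event defining $\pi_\Gamma$ is decided by an adaptive procedure that reveals at most $Lt$ states, where $L:=3\Delta N\ell$. Its conditional probability is thus a sum, over transcripts, of monomials $(z-2\eta)^i\eta^j(1-z)^k$ with $i+j+k\le Lt$. Only the relative order of finitely many edges matters, so $\pi_\Gamma$ is a finite average of such sums, and hence a polynomial. Comparing monomial by monomial, for complex $z$ with $|z-p|\le\delta\min\{p-2\eta,1-p\}$ we get
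\[
|\pi_\Gamma(z)|\le(1+\delta)^{Lt}\pi_\Gamma(p).
\]
Choose $\delta>0$ with $(1+\delta)^L\le e^{c_3/4}$. By Proposition \ref{p.peierls}, the terms of (\ref{e.series}) with a given $t$ then have total modulus at most $C_3e^{-c_3t/2}$ on this disk. So the series converges uniformly there, and its sum is holomorphic near $p$.
\end{proof}

\section{Two infinite clusters on a free product}\label{s.example}

\begin{proof}[Proof of Proposition \ref{p.example}]
The graph consists of copies of $\Z^2$, joined in a tree-like way by bridges, with one bridge at each vertex. Suppose we enter a copy at $v$. The expected number of other open bridges attached to the cluster of $v$ within this copy is at least $p(4p+8p^2)$, which exceeds 1 at $p=0.45$. So $p_c\le0.45$, by comparison with a branching process.

Let $x,y$ be neighbors in one copy, and let $p=1/2$. With positive probability, independently of the edges of this copy, both $x$ and $y$ are joined to infinity through their own bridges. Vertices of the copy cannot be connected by paths that leave it. So it suffices to prove that, in critical percolation on $\Z^2$,
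\begin{equation}\label{e.planar}
\Pr_{1/2}\bigl(\Cl_x\ne\Cl_y,\ \tau(\Cl_x,\Cl_y)\ge t\bigr)\ge a\,t^{-A}.
\end{equation}
We use two standard consequences of RSW theory \cite[Chapter 11]{Grimm}. Open radial crossings, open circuits and closed dual circuits in annuli of a fixed shape have probability bounded away from 0. Also, the probability of an open path from $o$ to distance $j$ is at most $Cj^{-\eps}$, for some $\eps\in(0,1)$. Below, the $a_i$ are positive constants, and $n$ is large.

Write $\Lambda_n=[-n,n]^2$. With probability at least $a_1$, both $\Lambda_{2n}\setminus\Lambda_n$ and $\Lambda_{5n}\setminus\Lambda_{4n}$ contain open circuits around the origin. Condition on the innermost such circuit $\sigma$ in the first annulus, and on the outermost one $\sigma'$ in the second. The edges between them are still independent and unbiased. Let $\varphi$ be the indicator that $\sigma$ is connected to $\sigma'$; it is a function of these edges. Comparing with a radial crossing of $\Lambda_{5n}\setminus\Lambda_n$ and with a closed dual circuit in $\Lambda_{4n}\setminus\Lambda_{2n}$, we get $\operatorname{Var}(\varphi)\ge a_2$.

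We can compute $\varphi$ by choosing an integer $k\in(2n,4n)$ uniformly, and exploring, between $\sigma$ and $\sigma'$, all open paths from the boundary of $\Lambda_k$. Each edge is revealed with probability at most $\delta:=C'n^{-\eps}$. The OSSS inequality \cite{OSSS} implies that $\operatorname{Var}(\varphi)$ is at most $\delta$ times the expected number of pivotal edges. Hence the number $Y$ of closed pivotal edges has $\E Y\ge2a_3n^\eps$, and so $\E[Y;\,Y\ge a_3n^\eps]\ge a_3n^\eps$.

If $Y>0$, then $\sigma$ and $\sigma'$ lie in distinct clusters of $\Z^2$, and all $Y$ closed pivotal edges are touching edges of these two clusters. Therefore
\[
\sum_{uv\subset\Lambda_{5n}}\Pr_{1/2}\bigl(\Cl_u\ne\Cl_v,\ \tau(\Cl_u,\Cl_v)\ge a_3n^\eps\bigr)\ge a_1a_3n^\eps,
\]
where the sum is over edges. Its $O(n^2)$ terms are equal by symmetry. Taking $n$ to be a large multiple of $t^{1/\eps}$ gives (\ref{e.planar}).
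\end{proof}

\end{document}
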